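\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\scb}{\mathscr{B}}
\newcommand{\di}{\partial}

\title{Buildings with Finite and Infinite Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer a question of Tits by constructing thick generalised polygons
with finitely many points on each line and infinitely many lines through
each point. Such generalised $m$-gons exist for every even $m\geq4$. Lines
may have $s+1$ points for any $s\geq9$ if $m=4$, any $s\geq4$ if $m=6$ or
$8$, and any $s\geq3$ if $m\geq10$. For large $s$ there are chamber
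transitive examples, and when $m\geq6$ there are examples whose
collinearity graph is distance transitive. We also determine the
irreducible affine types in which a thick regular building can have both a
finite and an infinite parameter.
\end{abstract}

\maketitle

\section*{Introduction}

A regular building has a \textit{parameter system} $\{q_i\}_{i\in I}$,
where $q_i+1$ is the number of chambers on a panel of type $i$. Parkinson
\cite{P} shows that when all of the $q_i$ are finite, the averaging
operators on the chamber set span an algebra $\scb$ isomorphic to the Hecke
algebra with these parameters. He describes the relations that the Coxeter
graph imposes on the $q_i$, and remarks that this leaves open which
parameter systems really occur \cite[Section~2]{P}.

The essential case is rank $2$. Here the buildings are the generalised
$m$-gons, and the parameter system is the \textit{order} $(s,t)$: each line
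has $s+1$ points and each point is on $t+1$ lines. A finite thick
generalised $m$-gon has $m\in\{2,3,4,6,8\}$ by the theorem of Feit and
Higman \cite{FH}, which can be proved from the representation theory of
$\scb$ \cite{KS}. Moreover $t\leq s^2$ when $m=4$ or $8$ \cite{Hig}, and
$t\leq s^3$ when $m=6$ \cite{HR}. Thus for $m\geq3$ one parameter bounds the
other, provided that both are known to be finite.

Tits asked whether this proviso is needed. A thick generalised $m$-gon with
$m\geq3$ is called \textit{semi-finite} if $s$ is finite and $t$ is
infinite, and the question is whether semi-finite polygons exist (see
\cite[Appendix~E]{VM} and \cite{Ch}). Since $s=t$ for odd $m$, only even
$m$ can occur.

The earlier results known to us are all nonexistence theorems. There is no
semi-finite quadrangle with $s=2$ (Cameron \cite{Ca}), with $s=3$ (Brouwer
\cite{Br}, and independently Kantor), or with $s=4$ (Cherlin \cite{Ch}).
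Bishnoi and De Bruyn \cite{BD1,BD2} exclude semi-finite hexagons with
$s\leq4$ that contain certain classical subhexagons. In this paper we show
that semi-finite polygons do exist, for every even $m\geq4$.

\subsection{Semi-Finite Polygons}
Our main result is Theorem~\ref{main}. It provides a generalised $m$-gon of
order $(s,t)$, for every infinite cardinal $t$, whenever $m$ is even and
\begin{equation}\label{range}
m=4,\ s\geq9;\qquad m\in\{6,8\},\ s\geq4;\qquad\text{or}\qquad
m\geq10,\ s\geq3.
\end{equation}
So neither the inequalities above nor the Feit--Higman restriction on $m$
hold when only one parameter is assumed finite.

We start from the free completion process of Hall \cite{Ha} and Tits
\cite{T}, which joins distant elements by new paths. That process puts
infinitely many points on each line. When lines have a fixed size, a new
path to a line must end at one of its existing points, and every choice may
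create a cycle that is too short. We therefore decide, as soon as a line is
created, how every existing point will eventually project to it. This is a
colouring problem, which we solve by visiting the old lines in the order of
their creation. For quadrangles the colouring must also respect a dense
graph of promised collinearities, and a sum-free subset of a cyclic group
achieves this. The construction of quadrangles in Section~\ref{quad} is
short and can be read by itself.

\subsection{Automorphism Groups}
In Theorem~\ref{trans} we show that for every even $m\geq4$ and all large
$s$ there are chamber transitive examples. For $m\geq6$ we obtain examples
whose collinearity graphs are distance transitive. Here the order of
creation is replaced by a predimension inequality, an idea due to
Hrushovski \cite{Hr} and applied by Tent \cite{Te} to polygons with both
parameters infinite.

\subsection{Affine Buildings}
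In Theorem~\ref{affine} we show that a thick regular irreducible affine
building can have both a finite and an infinite parameter exactly in types
$\widetilde A_1$, $\widetilde C_2$ and $\widetilde G_2$. In the other types
the local finiteness assumed in \cite{P} follows from the finiteness of a
single parameter.

The pairs $(m,s)$ that we leave undecided are listed in the Appendix. We
also do not know whether a semi-finite polygon can have a strongly
transitive automorphism group.

\section{Generalised Polygons and Parameter Systems}

A \textit{generalised $m$-gon} is a point-line geometry whose incidence
graph has diameter $m$ and girth $2m$. It is \textit{thick} if all
valencies in this graph are at least $3$, and it then has an order $(s,t)$
\cite[Section~1.5]{VM}. Its \textit{chambers} are the incident point-line
pairs. We identify each line with its set of points.

Suppose that $m$ is even. A bipartite graph with all valencies at least $3$
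is a generalised $m$-gon as soon as it has no cycle of length less than
$2m$ and each point is within distance $m-1$ of each line. This is what we
will verify.

\begin{thm}\label{main}
Let $m$ be even, let $s$ be an integer satisfying \eqref{range}, and let
$t$ be an infinite cardinal. There is a generalised $m$-gon of order
$(s,t)$.
\end{thm}

It suffices to treat $t=\aleph_0$. Indeed, for fixed $m$ and $s$ the
semi-finite $m$-gons are the models of a countable first order theory. If
there is one, then by the L\"owenheim--Skolem theorems there is one of each
infinite cardinality. Since the diameter is finite, this cardinality is
equal to the second parameter.

\section{Generalised Quadrangles}\label{quad}

\subsection{Frames}
\begin{defn}
A \textit{frame} is a graph, whose vertices are called \textit{points},
together with a family of cliques of size $s+1$, called \textit{lines},
such that a point not on a line has exactly one neighbour on that line. An
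edge is \textit{loose} if it is not contained in a line.
\end{defn}

In a frame two lines share at most one point, and a triangle with an edge
in a line is contained in that line. A loose edge should be thought of as a
line of which only two points have been constructed so far.

\begin{lem}\label{limit}
Let $s\geq2$. A frame without loose edges that has $K_{\aleph_0,\aleph_0}$
as an induced subgraph is a semi-finite generalised quadrangle.
\end{lem}

\begin{proof}
The incidence graph has no cycle of length $4$ or $6$, and each point is
within distance $3$ of each line. It remains to show that each point $p$ is
on infinitely many lines.

Let $\{u_i\}$ and $\{w_j\}$ be the two parts of the induced subgraph. The
lines $u_iw_j$ are distinct, so each $u_i$ and each $w_j$ is on infinitely
many lines. If $p$ were equal or adjacent to each of $u_1,u_2,w_1,w_2$, it
would lie on all four lines joining them, and so would equal both $u_1$ and
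$u_2$. Thus one of these points, say $u$, is neither equal nor adjacent to
$p$. Each line through $u$ meets a line through $p$. These lines through
$p$ are distinct, because $u$ has only one neighbour on each of them.
\end{proof}

For the rest of this section let $s\geq9$, put $N=s-1$, and let
$D=\{3,4,5\}\subseteq\bz/N\bz$.

\begin{lem}\label{sumfree}
\begin{enumerate}
\item[(i)] If $a,b\in D$ then $a+b\notin D$.
\item[(ii)] If $A,B\subseteq\bz/N\bz$ and $|A|=|B|\geq N-2$, there is a
bijection $f:A\to B$ with $f(a)-a\in D$ for all $a\in A$.
\end{enumerate}
\end{lem}

\begin{proof}
For $a,b,c\in\{3,4,5\}$ we have $1\leq a+b-c\leq7<N$, which gives (i).
Adding $\{0,1\}$ to a nonempty proper subset of $\bz/N\bz$ enlarges it. So
for nonempty $A'\subseteq A$ we have $|A'+D|\geq\min(N,|A'|+2)$, and hence
$|(A'+D)\cap B|\geq|A'|$. Now (ii) follows from the marriage theorem.
\end{proof}

\subsection{The Construction}
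We build frames $X_1\subseteq X_2\subseteq\cdots$, each an induced subgraph
of the next. Every point $p$ has a \textit{date}, which is a nonnegative
integer, and a \textit{label} $c(p)\in\bz/N\bz$. A pair of points is
\textit{admissible} if their dates differ and the label of the later point
minus the label of the earlier point is in $D$. By Lemma~\ref{sumfree}(i),
\begin{equation}\label{notri}
\text{no three points are pairwise admissible.}
\end{equation}

Let $X_1$ be the graph $K_{\aleph_0,\aleph_0}$, with no lines. The points
of one part have date $0$ and label $0$, and those of the other part have
date $1$ and label $4$. We require the following.
\begin{enumerate}
\item[(Q1)] Every loose edge of $X_k$ is admissible.
\item[(Q2)] For $k\geq2$, the frame $X_k$ has $N$ new points, of date $k$
and with distinct labels. It has one new line $L_k$, made up of these
points and a loose edge of $X_{k-1}$.
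\end{enumerate}

\begin{prop}\label{step}
Suppose that $X_1,\ldots,X_k$ satisfy \emph{(Q1)} and \emph{(Q2)}, and let
$\{x,y\}$ be a loose edge of $X_k$. Then $X_{k+1}$ can be chosen with
$x,y\in L_{k+1}$.
\end{prop}

\begin{proof}
By (Q1) and \eqref{notri}, every triangle of $X_k$ has an edge in a line,
and so lies in a line. Hence $x$ and $y$ have no common neighbour. Let $Y$
be the set of points of $X_k$ adjacent to neither $x$ nor $y$. A line
through $x$ or $y$ misses $Y$. Every other line has exactly $N$ points in
$Y$.

We define $f:Y\to\bz/N\bz$ so that $f(p)-c(p)\in D$ for all $p\in Y$, and
so that $f$ is bijective on $L\cap Y$ for each line $L$ missing $x$ and
$y$. On points of date $0$ or $1$ put $f(p)=c(p)+4$.

Suppose that $f$ is defined on the points of $Y$ of date less than $j$,
where $2\leq j\leq k$. If $L_j$ contains $x$ or $y$, then $Y$ has no points
of date $j$. Otherwise let $r\leq2$ be the number of points of $L_j\cap Y$
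of date less than $j$. If $r=2$, these points form an admissible pair, say
with $c(p')-c(p)\in D$. Then $f(p)\neq f(p')$, since otherwise
\[
f(p)-c(p)=\bigl(f(p')-c(p')\bigr)+\bigl(c(p')-c(p)\bigr)
\]
would contradict Lemma~\ref{sumfree}(i). Thus exactly $N-r$ values are
still unused on $L_j$. There are $N-r$ points of date $j$ in $Y$, and they
have distinct labels. Lemma~\ref{sumfree}(ii) assigns the unused values to
them. This completes the definition of $f$.

Add a point $z_a$ of date $k+1$ and label $a$ for each $a\in\bz/N\bz$, and
make these points together with $x$ and $y$ into a line $L_{k+1}$. Join
each $p\in Y$ to $z_{f(p)}$. The new loose edges are admissible.

An old point other than $x$ and $y$ has exactly one neighbour on
$L_{k+1}$, namely $x$, $y$ or $z_{f(p)}$. Now consider $z_a$ and an old
line $L$. If $L$ contains $x$ or $y$, then it contains only one of them,
and this is the only neighbour of $z_a$ on $L$. Otherwise the only
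neighbour is the point $p\in L\cap Y$ with $f(p)=a$. So $X_{k+1}$ is a
frame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $m=4$]
Each $X_k$ has countably many edges, so we can schedule the applications of
Proposition~\ref{step} in such a way that every edge is eventually put in a
line. The union of the $X_k$ is a countable frame without loose edges, and
Lemma~\ref{limit} applies.
\end{proof}

\section{Generalised $m$-gons with $m\geq6$}\label{higher}

Let $m=2d$ with $d\geq3$, and put $e=d-1$.

\subsection{Guides}
By a \textit{geometry} we now mean a set of points with a family of
$(s+1)$-element subsets, called lines, whose incidence graph has no cycle
of length less than $4d$. We measure paths in the collinearity graph, and
write $\di$ for the distance there. The distance from a point to a line is
the least distance to a point of that line.

Two vertices of the incidence graph are joined by at most one path with
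fewer than $2d$ edges. This gives the following.

\begin{lem}\label{girth}
\begin{enumerate}
\item[(i)] If $\di(p,L)\leq d-1$, then $L$ has a unique point nearest
to~$p$.
\item[(ii)] A point at distance $d-1$ from $p$ lies on only one line $L$
with $\di(p,L)\leq d-2$.
\end{enumerate}
\end{lem}

\begin{defn}
A \textit{guide} on a geometry is a symmetric relation $\approx$ on its
points such that
\begin{enumerate}
\item[(G1)] $p\approx p'$ whenever $\di(p,p')\leq d-1$, and
\item[(G2)] if $\di(p,L)\geq d-1$, then $p$ is related to exactly one point
of $L$.
\end{enumerate}
\end{defn}

A guide records which pairs of points are to be non-opposite in the
finished polygon. Points at distance exactly $d$ are unrelated, as one sees
by applying (G1) and (G2) to the last line of a geodesic.

We enlarge a geometry $X$ with a guide in two ways. A \textit{pendant line}
consists of an old point $x$ and $s$ new points, which we call
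\textit{private}. An \textit{ear} joins old points $x\approx y$ with
$\di(x,y)\geq d$. It consists of lines $M_1,\ldots,M_e$ and \textit{joints}
$x=x_0,x_1,\ldots,x_e=y$. The \textit{inner} joints $x_1,\ldots,x_{e-1}$
are new, and $M_j$ consists of $x_{j-1}$, $x_j$ and $s-1$ new
\textit{private} points. Since in fact $\di(x,y)\geq d+1$, the result is
again a geometry.

From now on $\di$ refers to the enlarged geometry. Conditions (G1) and (G2)
still hold for old points and old lines, since $\{x,y\}$ is the only old
pair that has come within distance $d-1$. A geodesic of length $d$ between
old points begins or ends with an old line. Hence
\begin{equation}\label{opp}
\text{old points at distance $d$ are still unrelated.}
\end{equation}

Call a geometry \textit{constructible} if it is obtained from a single
point by adding finitely many pendant lines and ears.

\begin{lem}\label{greedy}
Let $X$ be constructible.
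\begin{enumerate}
\item[(i)] Let $s\geq4$, and let $K$ be a set of points such that each line
not contained in $K$ has at most two points in $K$. There is a set $O$,
disjoint from $K$, that meets each line not contained in $K$ exactly once.
\item[(ii)] Let $r\geq3$, and let $U$ be a set with at most $r$ points on
each line. Then $U$ can be coloured with $r$ colours so that distinct
collinear points have distinct colours.
\end{enumerate}
\end{lem}

\begin{proof}
Follow the construction of $X$. For (i), we only ever put private points in
$O$. Each new line has at most one old point and at least three private
points. If it is not contained in $K$ and has no old point in $O$, choose
one of its private points outside $K$.

For (ii), colour the inner joints of each ear first. Each of them is
collinear with at most two points already coloured. Then give the private
points of each new line the colours not yet used on that line.
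\end{proof}

\subsection{Extending a Guide}
\begin{prop}\label{extend}
Suppose that $s\geq4$, or that $s=3$ and $d\geq5$. A guide on a
constructible geometry $X$ extends over any pendant line and any ear.
\end{prop}

\begin{proof}[Proof for pendant lines]
Let the new line be attached at $x$. Let $B$ be the set of old points
within distance $d-2$ of $x$, and let $U$ be the set of old points
unrelated to $x$. An old line has no point in $U$ if it meets $B$, and has
exactly $s$ points in $U$ otherwise. Use Lemma~\ref{greedy}(ii) to colour
$U$ by the $s$ new points. Relate each new point $z$ to the points of the
new line, to the points of $B$, and to the points of colour $z$.

The old points within $d-1$ of $z$ are those of $B$, so (G1) holds. If $L$
is old and $\di(z,L)\geq d-1$, then either $L$ has one point in $B$ and
none in $U$, or it misses $B$ and has one point of colour $z$. Finally, an
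old point outside $B$ is related either to $x$ or to its own colour, and to
no other point of the new line. So (G2) holds.
\end{proof}

\begin{proof}[Proof for ears when $s\geq4$]
Let $F_j$ be the set of old points within distance $d-1$ of $x_j$. Let
$H_0\supseteq F_0$ and $H_e\supseteq F_e$ be the sets of old points related
to $x$ and to $y$. For $0<j<e$ we will find sets $O_j$ of old points such
that, with $H_j=F_j\cup O_j$,
\begin{equation}\label{O}
\begin{gathered}
O_j\cap(F_j\cup H_{j-1}\cup H_{j+1})=\emptyset,\\
|O_j\cap L|=1\quad\text{for each old line $L$ that misses $F_j$.}
\end{gathered}
\end{equation}

A path from $x_j$ to an old point passes through $x_{j-1}$ or $x_{j+1}$. So
an old line that meets $F_j$ lies in $F_{j-1}\cup F_j\cup F_{j+1}$, and
must miss $O_j$. With Lemma~\ref{girth}(i), it follows that \eqref{O}
implies
\begin{equation}\label{H}
|H_j\cap L|=1\quad\text{whenever $L$ is old and $\di(x_j,L)\geq d-1$.}
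\end{equation}
For $j=0$ and $j=e$ this is (G2).

Start with every $O_j$ empty, and choose them one at a time by applying
Lemma~\ref{greedy}(i) to $K=F_j\cup H_{j-1}\cup H_{j+1}$. A line that meets
$F_j$ is contained in $K$. A line that misses $F_j$ is at distance at least
$d-1$ from $x_{j-1}$ and $x_{j+1}$, and so has at most two points in $K$.
Thus the lemma applies, and we obtain \eqref{O}.

For $1\leq j\leq e$ let $B_j$ be the set of old points within distance
$d-2$ of $M_j$. By \eqref{opp} we have $H_0\cap F_1\subseteq F_0$ and
$H_e\cap F_{e-1}\subseteq F_e$. Together with \eqref{O} and
Lemma~\ref{girth}(i), this gives
\[
H_{j-1}\cap H_j=F_{j-1}\cap F_j=B_j.
\]
Let $U_j$ be the set of old points outside $H_{j-1}\cup H_j$. An old line
that meets $B_j$ lies in $F_{j-1}\cup F_j$, and so misses $U_j$. By
\eqref{H}, an old line that misses $B_j$ has exactly $s-1$ points in $U_j$.
Use Lemma~\ref{greedy}(ii) to colour $U_j$ by the $s-1$ private points of
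$M_j$.

Now relate all points of the ear to each other, and relate $x_j$ to the
points of $H_j$. Relate a private point $z$ of $M_j$ to the points of $B_j$
and to the points of $U_j$ of colour $z$. The old points within $d-1$ of
$z$ are those of $B_j$, so (G1) holds.

We check (G2). Each point of the ear is within $d-2$ of each line of the
ear, so these pairs impose no condition. For a joint and an old line use
\eqref{H}. If $z\in M_j$ is private, $L$ is old and $\di(z,L)\geq d-1$,
then either $L$ has one point in $B_j$ and none in $U_j$, or it misses
$B_j$ and has one point of colour $z$. Lastly, an old point outside $B_j$
lies in exactly one of $H_{j-1}$, $H_j$ and $U_j$, so it is related to
exactly one point of $M_j$.
\end{proof}

\begin{proof}[Proof for ears when $s=3$ and $d\geq5$]
The assumption $s\geq4$ was used only to choose the $O_j$ and to colour the
$U_j$. We will arrange \eqref{O} together with the condition that
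\begin{equation}\label{break}
\text{each ear of $X$ has a joint in $H_{j-1}\cup H_j$, for each
$1\leq j\leq e$.}
\end{equation}
Then the joints of an old ear that lie in $U_j$ never connect its two ends.
So the proof of Lemma~\ref{greedy}(ii) colours $U_j$ with two colours, and
the rest of the argument is unchanged.

We build all of the $O_j$ together, following the construction of $X$. A
pendant line has three private points and is treated as before, for each
$j$ in turn. Consider an ear of $X$, with joints $b_0,\ldots,b_e$. A
\textit{move} puts an inner joint $b$ into $O_j$. It is allowed if
$b\notin F_j\cup H_{j-1}\cup H_{j+1}$ and neither neighbouring joint is in
$O_j$.

For a line $L$ of this ear, let $J(L)$ be the set of $j$ with $0<j<e$ and
$L\cap F_j=\emptyset$. This is an interval, because
\[
\di(x_j,L)=\min\{j+\di(x,L),\ e-j+\di(y,L)\}.
\]
Suppose it is nonempty, say $J(L)=\{j_0+1,\ldots,j_1-1\}$. Each of
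$H_{j_0}$ and $H_{j_1}$ has exactly one point on $L$. Call $L$
\textit{bad} if neither of its joints is in
$H_{j_0}\cup\cdots\cup H_{j_1}$.

If $L$ is not bad after the moves have been made, then \eqref{O} can be
achieved on $L$. Indeed, on each maximal run of indices $j\in J(L)$ for
which $O_j$ contains no joint of $L$, we use the two private points
alternately. At most one end of such a run restricts the choice. So it
suffices to make moves that leave no bad line and that ensure
\eqref{break}.

Let $L$ be bad, let $b$ be an inner joint on $L$, and let $j\in J(L)$. The
move putting $b$ into $O_j$ is allowed unless $b'\in O_j$, where $b'$ is
the joint next to $b$ that is not on $L$.

First treat in turn the bad lines for which $J(L)=\{j\}$ is a singleton.
Since $e\geq4$, we can choose $b$ so that $b'$ is also inner. Suppose that
$b'\in O_j$. Then $b'$ was put there for a bad line $L'$ through $b'$ with
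$J(L')=\{j\}$. Reversing the new ear if necessary, assume that $j\geq2$.
Both $L$ and $L'$ meet $F_{j-1}$ and miss $F_j$, so both are within $d-2$
of $x_{j-2}$. As $b,b'\notin F_{j-1}$, both of these points are at distance
$d-1$ from $x_{j-2}$. By Lemma~\ref{girth}(i) the line $bb'$ is within
$d-2$ of $x_{j-2}$, and this contradicts Lemma~\ref{girth}(ii) at $b$. So
the move is allowed, and we make it.

Now make allowed moves until none is left. No bad line with $|J(L)|\geq2$
remains, since $b'$ cannot lie in two consecutive sets $O_j$.

Suppose that \eqref{break} fails for $j$. Reversing the new ear if
necessary, assume that $j<e$. Since no move is allowed, the inner joints
$b_1,b_2,b_3$ all lie in $H_{j+1}$. The lines $b_1b_2$ and $b_2b_3$ then
each have two points in $H_{j+1}$, so both are within $d-2$ of $x_{j+1}$.
But $b_2\notin F_j$, so $\di(x_{j+1},b_2)=d-1$. This again contradicts
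Lemma~\ref{girth}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $m\geq6$]
Start with one point and proceed in rounds, extending the guide by
Proposition~\ref{extend} after each addition. In each round, add a pendant
line at every point present at the start of the round. Then take in turn
the related pairs of those points, and join each by an ear if its distance
is still at least $d$.

The union is a countable geometry with infinitely many lines through each
point. Every point $p$ is related to some point of every line $L$, and so
$\di(p,L)\leq d-1$ in the union. Hence the union is a generalised $2d$-gon
of order $(s,\aleph_0)$.
\end{proof}

\section{Transitive Automorphism Groups}

\begin{thm}\label{trans}
Let $t$ be an infinite cardinal.
\begin{enumerate}
\item[(i)] If $s\geq125$, there is a generalised quadrangle of order
$(s,t)$ whose automorphism group is transitive on chambers.
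\item[(ii)] If $d\geq3$ and $s\geq3d+19$, there is a generalised $2d$-gon
of order $(s,t)$ whose automorphism group is transitive on the geodesics
$(p_0,\ldots,p_d)$ of the collinearity graph.
\end{enumerate}
\end{thm}

Every geodesic in (ii) extends to one of length $d$. So the group is
transitive on chambers, and the collinearity graph is distance transitive.
We have not tried to optimise the bounds on $s$.

\subsection{Two Lemmas}
The first lemma is a standard use of existentially universal structures
(see \cite{HW}). It reduces transitivity to amalgamation.

\begin{lem}\label{model}
Let $\cc$ be a first order class of incidence structures, closed under
unions of chains, and let $\Phi$ be a definable set of tuples. Suppose that
for all $X\in\cc$ and $a,b\in\Phi(X)$ there are embeddings $f,g$ of $X$
into a member of $\cc$ with $f(a)=g(b)$. Then each member of $\cc$ embeds
in a member whose automorphism group is transitive on $\Phi$.
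\end{lem}

\begin{proof}
By taking unions of chains, embed the given member in some $X\in\cc$ with
the following property: any set of existential formulas over a finite tuple
of $X$ that is realised in an extension of $X$ in $\cc$ is realised in $X$.

Call two finite tuples $a,b$ of $X$ \textit{compatible} if there are
embeddings $f,g$ as in the statement. Suppose they are, and let $c\in X$.
Applying the property to $g(X)$, we find $c'\in X$ such that $(b,c')$
satisfies every existential formula that $(a,c)$ satisfies. By compactness,
$X$ embeds in an elementary extension of itself by a map sending $(a,c)$ to
$(b,c')$. So these tuples are compatible.

Compatibility is therefore a back and forth system, and all tuples in
$\Phi(X)$ satisfy the same formulas. This remains true in elementary
extensions. In a strongly $\omega$-homogeneous elementary extension
\cite[Chapter~10]{Ho}, the automorphism group is transitive on $\Phi$.
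\end{proof}

Once Theorem~\ref{trans} is proved for one infinite $t$, it follows for all
$t$ by applying the L\"owenheim--Skolem theorems to the polygon together
with its group.

The second lemma replaces the order of construction. Consider a finite set
of points with lines of size $s+1\geq11$, any two lines sharing at most one
point. Let $C$ be a set of points that meets each line not contained in $C$
at most twice. Suppose that some pairs of points are declared
\textit{negligible}. For a subset $S$ of a line put
\[
w(S)=\begin{cases}
|S|-2&\text{if $|S|\geq3$,}\\
1/2&\text{if $S$ is a pair that is not negligible,}\\
0&\text{otherwise.}
\end{cases}
\]
Given a partition of the points outside $C$ into a sequence of
\textit{cells}, call $u\neq p$ a \textit{predecessor} of $p$ if $\{u,p\}$
lies in a line and is not negligible, and $u$ lies in $C$ or in a cell no
later than that of $p$.

\begin{lem}\label{cells}
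Suppose that for every set of points $A\supseteq C$,
\begin{equation}\label{charge}
\sum_{L\not\subseteq C}w(L\cap A)\leq|A\setminus C|.
\end{equation}
Then there is a sequence of cells with the following properties.
\begin{enumerate}
\item[(i)] Each line $L\not\subseteq C$ contains a cell, its
\emph{tail}, consisting of all but nine of its points. Those nine points
lie in $C$ or in earlier cells. All predecessors of a point in the tail lie
on $L$.
\item[(ii)] Every other cell is a single point with at most eight
predecessors.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A\supsetneq C$, and call $L\not\subseteq C$ \textit{active} if
$w(L\cap A)>0$. Share the weight of each active line equally among its $k$
points in $A$. Each receives at least $\max(1/4,1-2/k)$. By \eqref{charge},
some $p\in A\setminus C$ receives at most $1$ in total. If $p$ is on two
active lines, their sizes in $A$ are at most $(2,8)$, $(3,6)$ or $(4,4)$.
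If it is on three or four, they contain at most six other points of $A$.
So either $p$ is on just one active line, or its active lines contain at
most eight other points of $A$.

Starting with $A$ the set of all points, put such a point last and repeat.
This orders the points, with $C$ first. Let the tail of $L$ consist of its
points after the ninth. When such a point was removed, $L$ was its only
active line. In particular the tails are disjoint. Make the remaining
points outside $C$ into singletons, and order the cells by their first
elements.

Let $\{u,p\}$ be a collinear pair that is not negligible, with $u$ before
$p$. Its line was active when $p$ was removed. So if $p$ is in the tail of
$L$, then $u\in L$. Whether $p$ is in a tail or is a singleton, it follows
that $u$ lies in $C$ or in a cell no later than that of $p$. Hence the
predecessors of a point outside its own cell all come before it, and (i)
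and (ii) follow.
\end{proof}

\subsection{Quadrangles}
Let $s\geq125$. We now use labels in $\bz/(s+1)\bz$, and no dates. A pair
is \textit{admissible} if its labels differ by an integer strictly between
$(s+1)/3$ and $2(s+1)/3$. This is a symmetric condition, and \eqref{notri}
holds. With $h=\lfloor(s+1)/2\rfloor$, all of the differences
$h-20,\ldots,h+20$ are admissible.

Declare the admissible pairs to be negligible, and for a finite set $A$ of
points put
\[
\delta(A)=|A|-\sum_Lw(L\cap A).
\]
Call a labelled frame \textit{sparse} if the labels on each line are
distinct, all loose edges are admissible, and $\delta(A)\geq2$ whenever
$|A|\geq3$. Every triangle in a sparse frame lies in a line. Since
$\delta(L)=2$ for a line $L$, condition \eqref{charge} holds when $C$ is
empty or a line.

\begin{prop}\label{glue4}
Let $X_1,X_2$ be finite sparse frames whose intersection $K$ is either
\begin{enumerate}
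\item[(a)] a line of both, or
\item[(b)] a loose edge of $X_1$, where $X_2$ is a single line.
\end{enumerate}
Suppose that the labels agree on $K$. Then $X_1\cup X_2$ can be made into a
sparse frame by adding edges between $X_1\setminus K$ and $X_2\setminus K$.
\end{prop}

\begin{proof}
We first check the condition on $\delta$, which does not involve the new
edges. Let $|A|\geq3$. In case (a), monotonicity of $w$ gives
\[
\delta(A)-\delta(A\cap X_1)\geq
\delta\bigl((A\cap X_2)\cup K\bigr)-\delta(K)\geq0,
\]
and likewise with the indices interchanged. So we may assume that both sets
$A\cap X_i$ have at most two points, and then $\delta(A)\geq|A|-1\geq2$.

In case (b) we have $w(A\cap X_2)\leq|A\setminus X_1|$, so again
$\delta(A)\geq\delta(A\cap X_1)$, and we may assume $|A\cap X_1|\leq2$. If
$A\subseteq X_2$ then $\delta(A)=2$. Otherwise
$|A|-w(A\cap X_2)\geq5/2$, and the lines of $X_1$ have total weight at most
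$1/2$.

Apply Lemma~\ref{cells} to $X_2$ with $C=K$. Apply it to $X_1$ with $C=K$
in case (a) and with $C=\emptyset$ in case (b). We visit the pairs
consisting of a cell of $X_1$ and a cell of $X_2$ in lexicographic order,
adding admissible edges between the two cells without creating any
triangle. Thus a point off a line always has at most one neighbour on it.
When one cell is the tail of $M$, our aim is that every point of the other
cell should have a neighbour on $M$. The remaining pairs of a point and a
line lie within one of the $X_i$, so this aim produces a frame.

Consider a proposed admissible edge $pz$, and a common neighbour
$u\notin K$ on the same side as $p$. The edge $uz$ has already been added,
and is admissible. By \eqref{notri}, $up$ is not admissible, and so it lies
in a line. Thus $u$ is a predecessor of $p$. In the same way, a common
neighbour outside $K$ on the other side is a predecessor of $z$. If $z$ is
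in the tail of $M$ and $p$ has no neighbour on $M$, this second possibility
cannot occur.

For two singletons do nothing. For a singleton $p$ and the tail of a line
$M$, suppose that $p$ has no neighbour on $M$. The point $p$ has at most
eight predecessors and at most two neighbours in $K$. Each of these
excludes at most one point of $M$. At least $41-9$ points of the tail are
admissible with $p$, so we can add an edge.

Consider the tails of lines $L$ and $M$. If the lines meet there is nothing
to do. Otherwise the present edges between them form a matching. It covers
the nine points of each line outside its tail, and each of its edges
contains one of these $18$ points. Among unmatched points, the only
admissible pairs to be avoided are those with a common neighbour in $K$.
There are none in case (b), and they form a partial matching in case (a).

List the labels of the unmatched points of $L$ as $a_1<a_2<\cdots$ in
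$\{1,\ldots,s+1\}$. List those of $M$, after subtracting $h$, as
$b_1<b_2<\cdots$. Then $i\leq a_i,b_i\leq i+18$. Divide the indices into
consecutive groups of size two or three. Within each group choose a
bijection avoiding the forbidden partial matching, by extending that
matching and composing with a cyclic shift. Matched indices have
$|a_i-b_j|\leq20$, so the new edges are admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trans}\emph{(i)}]
Let $\cc$ be the class of frames without loose edges that admit a sparse
labelling, regarded as unlabelled incidence structures. By compactness, the
existence of the labelling can be tested on finite subsets. So $\cc$ is a
first order class closed under unions of chains.

By repeated use of Proposition~\ref{glue4}(b), every finite sparse frame
embeds in a member of $\cc$. This applies to $K_{r,r}$, with labels $0$ and
$h$ on its two parts. By compactness some member contains an induced
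$K_{\aleph_0,\aleph_0}$. The subgraph remains induced in larger members,
since these have no triangles of lines. So all of them are semi-finite, by
Lemma~\ref{limit}.

Let $X\in\cc$, and fix a sparse labelling. Any finite subset of $X$ lies in
a finite sparse frame induced from $X$. To see this, choose a finite set
$A$ containing it with $\delta(A)$ least possible. Suppose that
$L\not\subseteq A$ and $w(L\cap A)>0$. Adding $L$ to $A$ raises the weight
of $L$ by at least the number of new points. By minimality, $\delta$ and
the weights of all other lines are unchanged. After finitely many such
additions, every line of positive weight is contained in $A$, as required.

Given two chambers of $X$, take two copies of $X$, and translate the labels
of one so that the two distinguished points have the same label. Identify
the distinguished lines according to their labels.
Proposition~\ref{glue4}(a) and compactness give the embeddings needed in
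Lemma~\ref{model}, with $\Phi$ the set of chambers.
\end{proof}

\subsection{The Case $m\geq6$}
We return to the notation of Section~\ref{higher}, with $s\geq3d+19$. No
pair is negligible. For a finite set $\cl$ of lines in a geometry put
\[
\delta(\cl)=(d-1)\Bigl|\bigcup\cl\Bigr|-\bigl((d-1)(s+1)-d\bigr)|\cl|.
\]
Adding a line with $k$ points in $\bigcup\cl$ changes $\delta$ by
$d-(d-1)k$. Hence a nonempty set $\cl$ containing no cycle has
$\delta(\cl)\geq|\cl|+d-1$. Call a geometry \textit{sparse} if
$\delta(\cl)\geq2d-1$ whenever $|\cl|\geq d$. This need only be checked
when $\cl$ contains a cycle, and it implies that $\delta\geq0$.

A \textit{chain} $\gamma$ consists of the $d$ lines of a geodesic of length
$d$, with all of their points. We have $\delta(\gamma)=2d-1$. Any other
line meets $\gamma$ at most once.

In a finite sparse geometry, \eqref{charge} holds when $C$ is empty or a
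chain. Indeed, let $\cl$ be the set of lines not in $C$ with at least two
points in $A$. Then
\[
0\leq\frac{\delta(C\cup\cl)-\delta(C)}{d-1}
\leq|A\setminus C|-\sum_{L\in\cl}\Bigl(|L\cap A|-\frac d{d-1}\Bigr),
\]
and $d/(d-1)\leq3/2$. Condition \eqref{charge} also holds for a pendant
line or an ear by itself, with $C$ its set of old points. To see this,
charge the weight of each line to its private points in $A$, or to an inner
joint if it has none.

\begin{prop}\label{glue6}
Let $X_1$ be a finite sparse geometry with a guide. Form $Y=X_1\cup X_2$ by
attaching either
\begin{enumerate}
\item[(a)] another finite sparse geometry $X_2$ with a guide, along a
common chain, or
\item[(b)] a pendant line or an ear $X_2$.
\end{enumerate}
Then $Y$ is a sparse geometry, and the given guides extend to a guide
on~$Y$.
\end{prop}

\begin{proof}
Let $K=X_1\cap X_2$. In case (a), any two points of $K$ are within distance
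$d$ in $K$, so a path that leaves $K$ and returns at another point uses at
least $d$ lines outside $K$. It follows that $Y$ is a geometry and that
each $X_i$ is isometrically embedded. The two guides agree on $K$, as they
are determined there by distance.

If $\cl$ contains a cycle then $|\cl|\geq2d$, and we may suppose that the
set $\cl_1$ of its lines in $X_1$ has at least $d$ members. With
$\cl_2=\cl\setminus\cl_1$ we have
\[
\delta(\cl)-\delta(\cl_1)\geq\delta(K\cup\cl_2)-\delta(K)\geq0.
\]
In case (b), a cycle has more than $d$ old lines, and adding any set of new
lines does not decrease $\delta$. So $Y$ is sparse in both cases.

The set $K$ is the union of at most $d$ \textit{gates}, namely its lines in
case (a) and its points in case (b). Let $L$ and $M$ be lines on different
sides, neither contained in $K$, and let $p\notin K$ be on the side
opposite to $M$. We make two claims.
\begin{enumerate}
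\item[(1)] If $\di(p,M)\geq d$, at most $d+1$ points of $M$ are at distance
$d$ from $p$.
\item[(2)] If $\di(L,M)\geq d-1$, at most $d$ pairs in $L\times M$ are at
distance $d-1$.
\end{enumerate}
Both rest on the fact that a closed walk using some line exactly once has
length at least $2d$.

For (1), $M$ has at most one point in $K$. Suppose that geodesics of length
$d$ from $p$ to distinct points $z,z'\in M\setminus K$ meet the same gate,
at $g$ and $g'$. Either $g=g'$, or $p$ is not collinear with both. In each
case the closed walk through $z,g,g',z'$ has length at most $2d-1$ and uses
$M$ once, a contradiction.

For (2), distinct pairs are disjoint by Lemma~\ref{girth}(i). If their
geodesics met the same gate, we would obtain two closed walks, using $L$
and $M$ respectively exactly once, of total length at most $2d+2<4d$. This
is again a contradiction.

Start by relating the pairs given by the guides and all pairs within
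distance $d-1$. Then (G1) holds, and (G2) holds with `at most one' in place
of `exactly one'. The only case to check is that of a point $p\notin K$ and
a line $M\not\subseteq K$ on the other side. Here $p$ can be related only
to a point of $M\cap K$ and to a point at distance $d-1$. If these are
different, the first is at distance $d$ from $p$, and is unrelated to $p$
by isometry or by \eqref{opp}.

Form cells and visit their pairs exactly as in Proposition~\ref{glue4}. We
relate a further pair $p,z$ only if $\di(p,z)>d$, no point collinear with
$p$ is related to $z$, and no point collinear with $z$ is related to $p$.
This preserves the `at most one' condition. If $\di(p,z)>d$ and $u$ is
collinear with $p$ and related to $z$, then $\di(u,z)\geq d$. So the pair
$u,z$ comes from one of the guides or from an earlier choice, and $u$ is a
predecessor of $p$.

For a singleton $p$ and the tail of $M$, suppose that $p$ is related to no
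point of $M$. Then $\di(p,M)\geq d$, and each predecessor of $p$ is related
to at most one point of $M$. By (1), at most $d+9$ of the $s-8$ points of
the tail are excluded. Relate $p$ to one of the others.

For the tails of $L$ and $M$, there is nothing to do if $\di(L,M)\leq d-2$.
Otherwise the related pairs in $L\times M$ form a matching, which covers
the points outside the tails and has at most $18+d$ pairs by (2). So each
line has $r\geq2d+2$ unmatched points. By (1), each of these may be related
to at least $r-d-1\geq r/2$ unmatched points of the other line. The
marriage theorem completes the matching.

At the end every point is related to some point of every line, and so we
have a guide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trans}\emph{(ii)}]
Let $\cc$ be the class of sparse semi-finite $2d$-gons with $s+1$ points on
a line. It is a first order class closed under unions of chains. By
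Proposition~\ref{glue6}(b), the rounds used at the end of
Section~\ref{higher} embed every finite sparse geometry with a guide in a
member of $\cc$. In particular $\cc$ is nonempty.

Let $\cl$ be a finite set of lines of $X\in\cc$. Adding a path of
$k\leq d-2$ new lines between two points of $\bigcup\cl$ changes $\delta$
by at most $k-d+1<0$. Since $\delta\geq0$, finitely many such additions
give a finite subgeometry containing every geodesic of length at most $d-2$
between its points. The relation of being within distance $d-1$ in $X$ is a
guide on this subgeometry.

Given two geodesics of length $d$ in $X$, there is an isomorphism between
their chains taking one geodesic to the other. Proposition~\ref{glue6}(a)
and compactness now give the embeddings needed in Lemma~\ref{model}, with
$\Phi$ the set of these geodesics.
\end{proof}

\section{Affine Buildings}

We use the following theorem of Ronan and Tits (\cite{R1,RT}, see also
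\cite[Chapter~7]{R2}). Let $(m_{i,j})$ be a Coxeter matrix of rank $3$
whose Coxeter group is infinite, and let $q_0,q_1,q_2\geq2$ be cardinals.
If there is a generalised $m_{i,j}$-gon of order $(q_i,q_j)$ for each pair
$i\neq j$, then there is a building of this type with parameters
$q_0,q_1,q_2$.

\begin{thm}\label{affine}
A thick regular irreducible affine building with both a finite and an
infinite parameter has type $\widetilde A_1$, $\widetilde C_2$ or
$\widetilde G_2$. Conversely, let $q\geq9$ be a prime power and let $t$ be
an infinite cardinal. In these three types, every choice of
$q_i\in\{q,t\}$ with $q_i=q_j$ for odd $m_{i,j}$ is the parameter system of
a building.
\end{thm}

\begin{proof}
In all other types, each edge of the Coxeter graph has label $3$, or has
label $4$ and lies in a subgraph of type $C_3$. Across an edge of label $3$
the parameters are equal. An edge of label $4$ corresponds to a residue of
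a thick spherical building of type $C_3$, which is a Moufang quadrangle. By
the classification in \cite{TW}, the parameters of a Moufang quadrangle are
both finite or both infinite. As the Coxeter graph is connected, the first
statement follows.

For the converse, type $\widetilde A_1$ is realised by trees. There are
generalised $m$-gons of orders $(q,q)$ and $(t,t)$ for $m\in\{3,4,6\}$,
defined over fields of these cardinalities, and there are generalised
digons of all orders. Theorem~\ref{main} and duality provide quadrangles
and hexagons of orders $(q,t)$ and $(t,q)$. Now apply the theorem of Ronan
and Tits.
\end{proof}

\section*{Appendix: Parameters of Semi-Finite Polygons}

The table concerns generalised $m$-gons of order $(s,t)$, with
$2\leq s<\infty$ and $t$ infinite. Nonexistence for $m=4$ is from
\cite{Br,Ca,Ch}, and existence is Theorem~\ref{main}.
\[
\begin{array}{c|c|c|c}
m&\text{do not exist}&\text{undecided}&\text{exist}\\ \hline
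\text{odd}&\text{all }s&&\\
4&s\leq4&5\leq s\leq8&s\geq9\\
6,\ 8&&s=2,3&s\geq4\\
\text{even},\ \geq10&&s=2&s\geq3
\end{array}
\]

\begin{thebibliography}{99}

\bibitem{BD1} A. Bishnoi and B. De Bruyn, On semi-finite hexagons of order
$(2,t)$ containing a subhexagon, \textit{Ann. Comb.} 20 (2016).

\bibitem{BD2} A. Bishnoi and B. De Bruyn, On generalized hexagons of order
$(3,t)$ and $(4,t)$ containing a subhexagon, \textit{European J. Combin.}
62 (2017).

\bibitem{Br} A. E. Brouwer, A nondegenerate generalized quadrangle with
lines of size four is finite, in \textit{Advances in Finite Geometries and
Designs}, Oxford University Press, 1991.

\bibitem{Ca} P. J. Cameron, Orbits of permutation groups on unordered sets
II, \textit{J. London Math. Soc.} (2) 23 (1981).

\bibitem{Ch} G. Cherlin, Locally finite generalized quadrangles with at
most five points per line, \textit{Discrete Math.} 291 (2005).

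\bibitem{FH} W. Feit and G. Higman, The nonexistence of certain generalized
polygons, \textit{J. Algebra} 1 (1964).

\bibitem{HR} W. Haemers and C. Roos, An inequality for generalized
hexagons, \textit{Geom. Dedicata} 10 (1981).

\bibitem{Ha} M. Hall, Projective planes, \textit{Trans. Amer. Math. Soc.}
54 (1943).

\bibitem{Hig} D. G. Higman, Invariant relations, coherent configurations
and generalized polygons, in \textit{Combinatorics}, Reidel, 1975.

\bibitem{HW} J. Hirschfeld and W. H. Wheeler, \textit{Forcing, Arithmetic,
Division Rings}, Lecture Notes in Math. 454, Springer, 1975.

\bibitem{Ho} W. Hodges, \textit{Model Theory}, Cambridge University Press,
1993.

\bibitem{Hr} E. Hrushovski, A new strongly minimal set, \textit{Ann. Pure
Appl. Logic} 62 (1993).

\bibitem{KS} R. Kilmoyer and L. Solomon, On the theorem of Feit--Higman,
\textit{J. Combin. Theory Ser. A} 15 (1973).

\bibitem{P} J. Parkinson, Buildings and Hecke algebras, \textit{J. Algebra}
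297 (2006).

\bibitem{R1} M. Ronan, A construction of buildings with no rank 3 residues
of spherical type, in \textit{Buildings and the Geometry of Diagrams},
Lecture Notes in Math. 1181, Springer, 1986.

\bibitem{R2} M. Ronan, \textit{Lectures on Buildings}, Academic Press,
1989.

\bibitem{RT} M. Ronan and J. Tits, Building buildings, \textit{Math. Ann.}
278 (1987).

\bibitem{Te} K. Tent, Very homogeneous generalized $n$-gons of finite
Morley rank, \textit{J. London Math. Soc.} (2) 62 (2000).

\bibitem{T} J. Tits, Endliche Spiegelungsgruppen, die als Weylgruppen
auftreten, \textit{Invent. Math.} 43 (1977).

\bibitem{TW} J. Tits and R. M. Weiss, \textit{Moufang Polygons}, Springer,
2002.

\bibitem{VM} H. Van Maldeghem, \textit{Generalized Polygons}, Birkh\"auser,
1998.

\end{thebibliography}

\end{document}
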